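\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{\mathsf{E}}
\def\Gr{{\mathbf G}}
\def\HH{{\mathcal H}}
\def\A{{\mathcal A}}
\def\NN{{\mathcal N}}
\def\UU{{\mathcal U}}
\def\FF{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cp}{cap}

\title{On products of bricks in the Heisenberg group and the sum--product problem in the prime field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove the conjecture of Hegyv\'ari and Hennecart: for any finite set $A$ of real or complex numbers, the square of the brick $[A,A,0]$ in the Heisenberg group has $\gg |A|^4/\log^3|A|$ elements. The same method gives the sum--product exponent $4/3$ in the prime field $\F_p$, and solves the sum--product problem there, up to a constant factor, for all sets of size at least $p^{3/5}\log^{6/5}p$.
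}

\section{Introduction}

Let $\F$ be a field, let $p$ be an odd prime, and let $\F_p=\Z/p\Z$. For finite sets $A,B\subseteq\F$ put
\[
A\pm B=\{a\pm b ~:~ a\in A,\ b\in B\}\,,\qquad AB=\{ab ~:~ a\in A,\ b\in B\}\,,
\]
and define $A/B$ in the same way, omitting $b=0$. The sum--product problem of Erd\H{o}s and Szemer\'edi \cite{ES} asks how small $A+A$ and $AA$ can be simultaneously. For real sets the exponent $2-\eps$ is now known to be false \cite{BSSZ}. The basic positive result is the inequality of Solymosi \cite{Solymosi},
\begin{equation}\label{f:Solymosi}
|A+A|^2|AA|\gg \frac{|A|^4}{\log|A|}\,,\qquad A\subset\R\,.
\end{equation}
It gives the exponent $4/3$, which has since been raised slightly, see \cite{KS}, \cite{Cushman}. Its proof uses the order of $\R$ and does not carry over to $\F_p$.

The Heisenberg group $\HH$ over $\F$ consists of the matrices
\[
[x,y,z]=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad [x,y,z]\cdot[x',y',z']=[x+x',\,y+y',\,z+z'+xy']\,.
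\]
A {\it brick} is a set $[X,Y,Z]=\{[x,y,z] : x\in X,\, y\in Y,\, z\in Z\}$. For $\A=[A,A,0]$ we have
\[
\A^2=\{[x+u,\,y+v,\,xy] ~:~ x,u,y,v\in A\}\,,
\]
and therefore $|\A^2|\le\min\{|A|^4,\,|A+A|^2|AA|\}$. Hegyv\'ari and Hennecart \cite{HH} proved that $|\A^2|\gg_\eps|A|^{3+7/22-\eps}$ for $A\subset\R$, and conjectured that
\begin{equation}\label{f:conj}
|\A^2|\gg_\eps|A|^{4-\eps}\,.
\end{equation}
Up to the factor $|A|^\eps$, this conjecture contains \eqref{f:Solymosi}. Our starting point is the following result of Shkredov \cite[Theorem 2]{Sh}.

\begin{theorem}
Let $\A=[A,A,0]$. If $A\subset\R$, then $|\A^2|\gg|A|^{7/2+c}$ for an absolute constant $c>0$. If $A\subseteq\F_p$, then $|\A^2|\gg\min\{|A|^{7/2},\,p|A|^2\}$.
\end{theorem}

Further estimates over $\C$ and over finite fields are contained in \cite{AHKPV} and \cite{MW}. None of them reaches the exponent $4$. We prove the conjecture with only a logarithmic loss.

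\begin{theorem}\label{t:main}
Let $\F$ be a field of characteristic zero, and let $X,Y\subset\F$ be finite sets with $|X|,|Y|\ge2$. Then
\[
\big|[X,Y,0]^2\big|\gg\frac{|X|^2|Y|^2}{\log^3(|X||Y|)}\,.
\]
In particular, \eqref{f:conj} holds for all finite sets of real or complex numbers.
\end{theorem}

Some power of the logarithm is necessary, because of the multiplication table phenomenon for $X=Y=\{1,\dots,N\}$, see \cite{Ford}. Theorem \ref{t:main} also determines, up to logarithms, the least size of the square of a brick with given sides in every Heisenberg group $\HH_n$, see Corollary \ref{c:Hn}. For small subsets of the prime field we obtain the following.

\begin{theorem}\label{t:main_p}
Let $k$ be a positive integer, and let $A\subseteq\F_p$, $|A|\le p^{2^{-k}/18}$. Then
\[
\big|[A,A,0]^2\big|\gg_k|A|^{4-1/k}\,.
\]
\end{theorem}

Our second subject is the sum--product problem in $\F_p$, which goes back to Bourgain, Katz and Tao \cite{BKT}. Mohammadi and Stevens \cite{MS} reached the exponent $5/4$ for $|A|\ll p^{1/2}$. Recently Lewko \cite{Lewko} and, independently, Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter theorem over $\F_p$. From it Lewko derived the exponent $49/38-\eps$ for $|A|\le p^{1/3}$ and the exponent $52/41-\eps$ for $|A|\le p^{41/71}$. For large sets, Garaev \cite{Garaev} showed that $\max\{|A+A|,|AA|\}\gg\sqrt{p|A|}$ when $|A|\ge p^{2/3}$. He also constructed sets of every size with $\max\{|A+A|,|AA|\}\ll\sqrt{p|A|}$. We show that, up to logarithms, inequality \eqref{f:Solymosi} holds in $\F_p$ until it meets Garaev's example.

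\begin{theorem}\label{t:sp}
Let $A\subseteq\F_p$, $|A|\ge2$. Let $S$ be either $A+A$ or $A-A$, and let $\Pi$ be either $AA$ or $A/A$. Then
\[
|S|^2|\Pi|\gg\frac{|A|^4}{\log^3|A|}\qquad\mbox{or}\qquad |S||\Pi|\gg p|A|\,.
\]
In particular,
\begin{equation}\label{f:sp}
\max\{|A+A|,|AA|\}\gg\min\left\{\frac{|A|^{4/3}}{\log|A|}\,,\ \sqrt{p|A|}\right\}.
\end{equation}
\end{theorem}

Thus \eqref{f:sp} is optimal up to a constant factor for all $|A|\ge p^{3/5}\log^{6/5}p$.

The argument also applies to energies. Balog and Wooley \cite{BW} showed that any finite $A\subset\R$ splits into sets $B$ and $C$ with $\E^+(B),\E^\times(C)\le|A|^{3-\delta+o(1)}$, where $\delta>0$. The value $\delta=1/4$ was obtained in \cite{RSS} and $\delta=3/11$ in \cite{Xue}. We get $\delta=1/3$.

\begin{corollary}\label{c:BW}
Any $A\subseteq\F_p$ with $|A|\ge2$ has a partition $A=B\sqcup C$ such that
\[
\max\{\E^+(B),\E^\times(C)\}\ll\left(|A|^{8/3}+p^{-1/2}|A|^{7/2}\right)\log^5|A|\,.
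\]
In a field of characteristic zero the same holds without the term containing $p$.
\end{corollary}

The proofs have two ingredients. First, we apply the incidence theorem of \cite{Lewko}, \cite{MX} to level sets of Fourier transforms. These are very large subsets of $\F_p$, even when $A$ is small, so we need the theorem over $\F_p$ even to treat real sets. This gives two inequalities (Section \ref{sec:dual}) which bound multiplicative structure in terms of additive Fourier norms. Second, we apply these inequalities to extremal majorants of $A$ in place of its characteristic function. In Theorem \ref{t:main} the variables $x$ and $u$ receive majorants which are extremal for dual norms. We know almost nothing about either norm, but by convex duality their product is $O(|X|)$.

Logarithms are binary. We write $a\ll b$, $b\gg a$ or $a=O(b)$ if $a\le Cb$, where the constant $C$ is absolute unless a subscript indicates otherwise.

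\section{Notation}

We write $\F^*=\F\setminus\{0\}$ and denote the characteristic function of a set $A$ by $1_A$. The number of pairs $(a,a')\in A\times A$ with $a-a'=x$ is $r_{A-A}(x)$.

The letter $\Gr$ stands for a finite abelian group or for $\Z^r$. Its dual group carries the Haar probability measure, and
\begin{equation}\label{f:Fourier}
\FF f(\xi)=\sum_x f(x)\overline{\xi(x)}\,,\qquad f(x)=\int\FF f(\xi)\xi(x)\,d\xi\,,\qquad \|f\|_{(q)}:=\|\FF f\|_{L^q}\,.
\end{equation}
On $\Z^r$ we admit every function given by the second formula with $\FF f\in L^1$. The dual of the additive group $\F_p$ is identified with $\F_p$, so that $f(x)=p^{-1}\sum_\xi\FF f(\xi)e^{2\pi i\xi x/p}$.

If $f$ has finite support, then the distribution of the bounded function $|\FF f|$ is determined by the moments
\begin{equation}\label{f:moments}
\|f\|_{(2k)}^{2k}=\sum_{x_1+\dots+x_k=x'_1+\dots+x'_k}f(x_1)\cdots f(x_k)\overline{f(x'_1)\cdots f(x'_k)}\,.
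\end{equation}
For a finitely supported function on a field of characteristic zero, we compute $\|f\|_{(q)}$ in any finitely generated additive subgroup containing $\supp f$. By \eqref{f:moments} the choice of the subgroup does not matter.

The {\it energy} of $f$ is $\E(f)=\|f\|_{(4)}^4$, and $\E(A)=\E(1_A)$. We write $\E^+$ or $\E^\times$ according as the group is $\F$ or $\F^*$. For a real function $\psi$ of finite support put $(\psi\circ\psi)(x)=\sum_u\psi(u)\psi(u+x)$. The Fourier transform of this function is $|\FF\psi|^2$, whence
\begin{equation}\label{f:circ}
\|\psi\circ\psi\|_{(3/2)}=\|\psi\|_{(3)}^2\,.
\end{equation}
For real $f,g$ of finite support, the Parseval identity and H\"older's inequality give
\begin{equation}\label{f:Holder}
\Big|\sum_{x,x'}f(x)f(x')g(x-x')\Big|\le\int|\FF f|^2|\FF g|\le\|f\|_{(3)}^2\|g\|_{(3)}\,.
\end{equation}

\section{Preliminaries}

We rely on two external results. The first is the prime field case of \cite[Theorem 1]{Lewko}, see also \cite{MX}.

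\begin{theorem}\label{t:ST}
The number of incidences between $m$ points and $n$ lines in $\F_p^2$ is at most
\[
3(mn)^{2/3}+m+n+\frac{mn}{p}\,.
\]
\end{theorem}

The second is due to Vu, Wood and Wood \cite[Theorem 1.1]{VWW}.

\begin{theorem}\label{t:VWW}
Let $R$ be a finitely generated subring of a field of characteristic zero, and let $W\subset R\setminus\{0\}$ be finite. Then for infinitely many primes $p$ there is a ring homomorphism $\pi:R\to\F_p$ with $0\notin\pi(W)$.
\end{theorem}

In particular, $\pi$ can be made injective on any given finite subset of $R$.

From now on a {\it line} in $\F_p^2$ means a line parallel to neither axis, that is,
\[
\ell_{\rho,\zeta}=\{(\xi,\eta) ~:~ \xi+\rho\eta=\zeta\}\,,\qquad \rho\in\F_p^*\,,\quad \zeta\in\F_p\,.
\]

\begin{lemma}\label{l:lines}
Let $U,V\subseteq\F_p$ be nonempty, let $n=|U||V|$, and put $d(\ell)=|\ell\cap(U\times V)|-n/p$. Then\\
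$1)$ $|d(\ell)|\le\min\{|U|,|V|\}\le\sqrt n$, and $\sum_\zeta|d(\ell_{\rho,\zeta})|\le2n$ for every $\rho$;\\
$2)$ $\sum_\ell d(\ell)^2\le pn$;\\
$3)$ for any real $k\ge2$, the number of lines with $|d(\ell)|\ge k$ is $O(n^2/k^3)$.
\end{lemma}

\begin{proof}
Both $|\ell\cap(U\times V)|$ and $n/p$ lie between $0$ and $\min\{|U|,|V|\}$, and the lines with a given $\rho$ partition the plane. This gives 1).

Part 2) is the usual second moment computation. Over all $p^2+p$ affine lines, including those parallel to the axes, the numbers $|\ell\cap(U\times V)|$ have sum $(p+1)n$ and sum of squares $n^2+pn$. Hence $\sum_\ell d(\ell)^2\le n^2+pn-(p+1)n^2/p\le pn$.

Let $l$ be the number of lines in 3). By 1) we may assume that $k\le\sqrt n$. If $k\le n/p$, then $l\le pn/k^2\le n^2/k^3$ by 2). If $k>n/p$, then each of these lines contains at least $k+n/p$ points of $U\times V$, and Theorem \ref{t:ST} gives $(k-1)l\le3(nl)^{2/3}+n$. Thus $l\ll n^2/k^3+n/k\ll n^2/k^3$.
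\end{proof}

The next lemma allows us to pass from sets to functions. For $i\ge0$ let $\UU_i$ be the family of sets $U\subseteq\F_p$ with $2^{-i-1}<|U|/p\le2^{-i}$.

\begin{lemma}\label{l:layers}
Let $q\in\{4/3,3/2\}$, $1/q+1/q'=1$, and $L\ge2$. Let $f:\F_p\to\C$ satisfy $\|f\|_{(\infty)}\le L\|f\|_{(q)}$. Then one can write $\FF f=\sum_{U\ne\emptyset}c_U1_U$ so that $\sum_U|c_U|\le4L\|f\|_{(q)}$ and the numbers $a_i=2^{-i/q}\sum_{U\in\UU_i}|c_U|$ satisfy
\begin{equation}\label{f:layers1}
\sum_i a_i^q\ll\|f\|_{(q)}^q\,.
\end{equation}
If $g$ is another such function and $b_j$ are the corresponding numbers, then
\begin{equation}\label{f:layers2}
\sum_{i,j}a_ib_j\,(i+j+1)^{1/q'}\ll(\log L)^{3/q'}\|f\|_{(q)}\|g\|_{(q)}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be the positive or the negative part of ${\rm Re}\,\FF f$ or of ${\rm Im}\,\FF f$, and write $\Phi=\int_0^\infty1_{\{\Phi>s\}}\,ds$. These four expansions together give the coefficients $c_U$, and $\sum|c_U|\le4\|f\|_{(\infty)}$. The values of $s$ with $\{\Phi>s\}\in\UU_i$ form an interval, possibly empty, with endpoints $s_i\le s_{i+1}$. We have
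\[
2^{-i}(s_{i+1}-s_i)^q\le2^{-i}(s_{i+1}^q-s_i^q)\le2\int_{s_i}^{s_{i+1}}qs^{q-1}\,\frac{|\{\Phi>s\}|}{p}\,ds\,.
\]
The sum of the right--hand sides over $i$ is $2\|\Phi\|_{L^q}^q$, and \eqref{f:layers1} follows.

Next, for $0\le\theta\le1$ we claim that
\[
\sum_i(i+1)^\theta a_i\ll(\log L)^{\theta+1/q'}\|f\|_{(q)}\,.
\]
For the terms with $i\le4\log L$ this follows from \eqref{f:layers1} and H\"older's inequality. For the other terms $a_i\le4L2^{-2i/3}\|f\|_{(q)}\le4\cdot2^{-5i/12}\|f\|_{(q)}$, and they contribute $O(\|f\|_{(q)})$. Since $(i+j+1)^{1/q'}\le(i+1)^{1/q'}+(j+1)^{1/q'}$, the claim with $\theta=0$ and $\theta=1/q'$ gives \eqref{f:layers2}.
\end{proof}

\section{On incidences for large subsets of the dual group}
\label{sec:dual}

For functions $f,g$ of finite support on a field $\F$ and for $\rho\in\F^*$ put
\[
B_\rho(f,g)(x)=f(x)g(\rho x)\quad\mbox{if } x\ne0\,,\qquad B_\rho(f,g)(0)=0\,.
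\]
For a finite nonempty set $T\subseteq\F^*$ put
\[
\NN_T(f,g)=\Big(\sum_{\rho\in T}\|B_\rho(f,g)\|_{(3)}^3\Big)^{1/3}.
\]
Young's inequality bounds each single norm $\|B_\rho(f,g)\|_{(3)}$ by $2\|f\|_{(3/2)}\|g\|_{(3/2)}$. We show that taking all $\rho\in T$ together costs only a logarithm.

\begin{proposition}\label{p:third}
Let $L\ge2$, $p\ge L^6$ and $\emptyset\ne T\subseteq\F_p^*$. Let $f,g:\F_p\to\C$ satisfy $\|f\|_{(\infty)}\le L\|f\|_{(3/2)}$ and $\|g\|_{(\infty)}\le L\|g\|_{(3/2)}$. Then
\[
\NN_T(f,g)\ll\min\{\log L,\,\log(2|T|)\}\cdot\|f\|_{(3/2)}\|g\|_{(3/2)}\,.
\]
\end{proposition}

\begin{proof}
Consider first the functions $f_U,f_V$ with Fourier transforms $1_U,1_V$, where $U\in\UU_i$ and $V\in\UU_j$. We use the notation of Lemma \ref{l:lines}. Since
\[
f_U(x)f_V(\rho x)=p^{-2}\sum_{\xi\in U,\,\eta\in V}e^{2\pi i(\xi+\rho\eta)x/p}\,,\qquad f_U(0)f_V(0)=\frac{n}{p^2}\,,
\]
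the Fourier transform of $B_\rho(f_U,f_V)$ at $\zeta$ equals $d(\ell_{\rho,\zeta})/p$. Therefore
\[
\NN_T(f_U,f_V)^3=p^{-4}\sigma\,,\qquad\mbox{where}\quad \sigma=\sum_{\rho\in T}\sum_\zeta|d(\ell_{\rho,\zeta})|^3\,.
\]
Put $\Delta=\max\{2,\sqrt{n/|T|},\,n/p\}$. By parts 1) and 2) of Lemma \ref{l:lines}, the lines with $|d(\ell)|\le\Delta$ contribute to $\sigma$ at most
\[
\min\{2|T|n\Delta^2,\ pn\Delta\}\ll|T|n+n^2\,.
\]
By part 3), each dyadic range of $|d(\ell)|$ between $\Delta$ and $\sqrt n$ contributes $O(n^2)$. As $\sqrt n/\Delta\le\min\{\sqrt{|T|},\,p/\sqrt n\}$, we get
\[
\sigma\ll n^2\min\{\log(2|T|),\ i+j+1\}+|T|n\,.
\]
Part 1) alone gives $\sigma\le2|T|n\min\{|U|,|V|\}^2\ll n^2|T|2^{-|i-j|}$. Also, $p^{-4}|T|n\le p^{-1}$. Altogether,
\[
\NN_T(f_U,f_V)\ll2^{-2(i+j)/3}\min\{(i+j+1)^{1/3},\ w(i-j)\}+p^{-1/3}\,,
\]
where $w(s)=\min\{\log(2|T|),\,|T|2^{-|s|}\}^{1/3}$.

Now expand $\FF f$ and $\FF g$ by Lemma \ref{l:layers} with $q=3/2$. The map $B_\rho$ is bilinear, so the triangle inequality gives
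\[
\NN_T(f,g)\ll\sum_{i,j}a_ib_j\min\{(i+j+1)^{1/3},\ w(i-j)\}+p^{-1/3}L^2\|f\|_{(3/2)}\|g\|_{(3/2)}\,.
\]
The last term is acceptable because $p\ge L^6$. The bound with $\log L$ now follows from \eqref{f:layers2}. For the other bound, note that $\sum_{s\in\Z}w(s)^{3/2}\ll\log^{3/2}(2|T|)$. Young's inequality on $\Z$ and \eqref{f:layers1} give
\[
\sum_{i,j}a_ib_jw(i-j)\le\|a\|_{\ell^{3/2}}\|b\|_{\ell^{3/2}}\|w\|_{\ell^{3/2}}\ll\log(2|T|)\,\|f\|_{(3/2)}\|g\|_{(3/2)}\,.\qedhere
\]
\end{proof}

\begin{corollary}\label{c:third}
Let $\F$ have characteristic zero, let $f,g:\F\to\C$ have finite support, and let $T\subset\F^*$ be finite and nonempty. Then
\[
\NN_T(f,g)\ll\log(2|T|)\,\|f\|_{(3/2)}\|g\|_{(3/2)}\,.
\]
\end{corollary}

\begin{proof}
The ring $R$ generated by $T$, $\supp f$ and $\supp g$ is countable. By Theorem \ref{t:VWW} there are homomorphisms $\pi_\nu:R\to\F_{p_\nu}$, $p_\nu\to\infty$, such that any given finite subset of $R$ is mapped injectively for all large $\nu$.

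For a finitely supported function $h$ on $R$ and large $\nu$, let $h_\nu$ be the function on $\F_{p_\nu}$ which equals $h(x)$ at $\pi_\nu(x)$ for $x\in\supp h$, and vanishes elsewhere. Each moment \eqref{f:moments} of $h_\nu$ coincides with that of $h$ for large $\nu$, and the functions $\FF{h}_\nu$ are uniformly bounded. By the Weierstrass approximation theorem, $\|h_\nu\|_{(q)}\to\|h\|_{(q)}$ for $1\le q<\infty$. Moreover,
\[
\|h_\nu\|_{(\infty)}\le|\supp h|\cdot\max|h|\le|\supp h|\cdot\|h_\nu\|_{(3/2)}\,.
\]
Hence, for large $\nu$, Proposition \ref{p:third} applies to $f_\nu$, $g_\nu$ and $\pi_\nu(T)$, with $L$ independent of $\nu$. Once $\pi_\nu$ is injective on $\{0\}\cup T\cup\supp f\cup\supp g\cup(T\cdot\supp f)$, we have $B_{\pi_\nu(\rho)}(f_\nu,g_\nu)=(B_\rho(f,g))_\nu$ for all $\rho\in T$. It remains to let $\nu\to\infty$.
\end{proof}

For the sum--product problem we need a fourth moment estimate. Below $\chi$ runs over the multiplicative characters of $\F_p$, with $\chi(0)=0$, and $\chi_0$ is the principal character. The first step of the next proof is the familiar reduction of products of differences to collinear triples, see, e.g., \cite{MPRRS}.

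\begin{lemma}\label{l:fourth}
For nonempty $U,V\subseteq\F_p$ one has
\[
\frac1{p-1}\sum_{\chi\ne\chi_0}\Big|\sum_{\xi\in U,\,\eta\in V}\chi(\xi+\eta)\Big|^4\ll|U|^3|V|^3\log\frac{2p^2}{|U||V|}\,.
\]
\end{lemma}

\begin{proof}
Assume that $|U|\le|V|$, and put $m=|U|^2$, $n=|V|^2$ and $Q=(-U)\times(-U)$. Let $d(\ell)=|\ell\cap(V\times V)|-n/p$ and $S_\xi(\chi)=\sum_{\eta\in V}\chi(\xi+\eta)$. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_{\xi\in U}S_\xi(\chi)\Big|^4\le m\sum_{\xi,\xi'\in U}\big|S_\xi(\chi)\overline{S_{\xi'}(\chi)}\big|^2\,.
\]
Fix $z=(-\xi,-\xi')\in Q$. Then $S_\xi(\chi)\overline{S_{\xi'}(\chi)}=\sum_{s\ne0}r_z(s)\chi(s)$, where $r_z(s)$ counts the points $(\eta,\eta')\ne z$ of $V\times V$ on the line $\xi+\eta=s(\xi'+\eta')$. These are exactly the lines through $z$. Subtracting the constant $n/p$ from $r_z$ does not change the sum when $\chi\ne\chi_0$. By the Parseval identity on $\F_p^*$, the left--hand side in the lemma is therefore at most $m\sigma$, where
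\[
\sigma=\sum_{z\in Q}\sum_{s\ne0}\Big(r_z(s)-\frac np\Big)^2=\sum_{z\in Q}\ \sum_{\ell\ni z}\big(d(\ell)-1_{V\times V}(z)\big)^2\,.
\]
It suffices to prove that $\sigma\ll m^{1/2}n^{3/2}\log(2p/|V|)$.

Put $\Delta=2\sqrt{n/m}\ge2$. Since $\sum_s|r_z(s)-n/p|\le2n$ for each $z$, the lines with $|d(\ell)|\le\Delta$ contribute at most $2mn(\Delta+1)\ll m^{1/2}n^{3/2}$. Any other line contributes $O(|\ell\cap Q|\,d(\ell)^2)$.

For the lines with $|d(\ell)|\le n/p$ we apply part 2) of Lemma \ref{l:lines} to $V\times V$ and to $Q$. With the Cauchy--Schwarz inequality this gives
\[
\sum_{|d(\ell)|\le n/p}|\ell\cap Q|\,d(\ell)^2\le\frac mp\sum_\ell d(\ell)^2+\frac np\sum_\ell\Big||\ell\cap Q|-\frac mp\Big|\,|d(\ell)|\le mn+m^{1/2}n^{3/2}\,.
\]

The remaining lines fall into at most $\log(2p/|V|)$ dyadic classes $k<|d(\ell)|\le2k$, where $\max\{\Delta,n/p\}\le k\le\sqrt n$. By Lemma \ref{l:lines} such a class consists of $l\ll\min\{n^2/k^3,\,pn/k^2\}$ lines. By Theorem \ref{t:ST} its contribution is
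\[
\ll k^2\Big((ml)^{2/3}+m+l+\frac{ml}{p}\Big)\ll m^{2/3}n^{4/3}+mn+\frac{n^2}{k}\ll m^{1/2}n^{3/2}\,,
\]
because $m\le n$ and $k\ge\Delta$.
\end{proof}

\begin{proposition}\label{p:fourth}
Let $L\ge2$, and let $f:\F_p\to\C$ satisfy $\|f\|_{(\infty)}\le L\|f\|_{(4/3)}$. Then
\[
\Big(\frac1{p-1}\sum_{\chi\ne\chi_0}\Big|\sum_xf(x)^2\chi(x)\Big|^4\Big)^{1/4}\ll(\log L)^{3/4}\,\|f\|_{(4/3)}^2\,.
\]
\end{proposition}

\begin{proof}
Let $U\in\UU_i$, $V\in\UU_j$, and let $f_U,f_V$ be as above. For $\chi\ne\chi_0$ and every $\zeta\in\F_p$ we have $\sum_x\chi(x)e^{2\pi i\zeta x/p}=\tau(\chi)\overline{\chi(\zeta)}$, where the Gauss sum $\tau(\chi)$ has modulus $\sqrt p$. Thus
\[
\Big|\sum_xf_U(x)f_V(x)\chi(x)\Big|=p^{-3/2}\Big|\sum_{\xi\in U,\,\eta\in V}\chi(\xi+\eta)\Big|\,,
\]
and Lemma \ref{l:fourth} gives
\[
\Big(\frac1{p-1}\sum_{\chi\ne\chi_0}\Big|\sum_xf_U(x)f_V(x)\chi(x)\Big|^4\Big)^{1/4}\ll2^{-3(i+j)/4}(i+j+1)^{1/4}\,.
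\]
Now expand both factors of $f^2$ by Lemma \ref{l:layers} with $q=4/3$, and apply the triangle inequality and \eqref{f:layers2}.
\end{proof}

\section{On products of bricks in the Heisenberg group}

We begin by constructing the majorants. The duality between majorant problems in $L^q$ and in $L^{q'}$ is classical, see \cite{Bachelis}, \cite{Fournier}. The norm $\|\cdot\|_{(3)}$ is not monotone on nonnegative functions, see \cite{GR}, and so the extremal function must be allowed to be positive outside our set.

Let $X\subseteq D\subseteq\Gr$, where $X$ is finite and nonempty. Denote by $\mathcal K(D)$ the set of all functions $\psi\ge0$ which vanish outside $D$ and satisfy
\[
\|\psi\|_{(3)}<\infty\,,\qquad \sum_{x\in X}\min\{\psi(x),1\}\ge\frac{|X|}2\,.
\]
Put $\kappa(D)=\inf\{\|\psi\|_{(3)} : \psi\in\mathcal K(D)\}$. For $\psi\in\mathcal K(D)$ we have $\|\psi\|_{(3)}\ge\|\psi\|_{(2)}\ge|X|^{1/2}/2$. Also $1_X\in\mathcal K(D)$. Hence
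\begin{equation}\label{f:kappa}
|X|^{1/2}/2\le\kappa(D)\le|X|^{2/3}\,.
\end{equation}

\begin{lemma}\label{l:majorants}
There are sets $X',X''\subseteq X$ of size at least $|X|/4$ and real functions $F,\psi$ on $\Gr$ such that\\
$1)$ $F\ge1_{X'}$ on $D$, and $\|F\|_{(3/2)}=|X|/\kappa(D)$;\\
$2)$ $\psi\ge1_{X''}$ everywhere, $\supp\psi\subseteq D$, and $\|\psi\|_{(3)}=4\kappa(D)$;\\
$3)$ if $D$ is finite, then $\|f\|_{(\infty)}\le|D|\,\|f\|_{(3/2)}$ for $f=F$ and for $f=\psi\circ\psi$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(D)$. The Fourier transforms of the functions in $\mathcal K(D)$ form a closed convex subset of the reflexive space $L^3$. So the infimum is attained at some $\psi_0$. Put $\psi=4\psi_0$ and $X''=\{x\in X:\psi_0(x)\ge1/4\}$. Then $|X|/2\le|X''|+|X|/4$, and 2) holds.

Define $F_0$ by $\FF{F}_0=|\FF\psi_0|\FF\psi_0$. This function is real because $\psi_0$ is real, and $\|F_0\|_{(3/2)}=\kappa^2$. For any $\psi_1\in\mathcal K(D)$, the derivative of $\|\psi_0+s(\psi_1-\psi_0)\|_{(3)}^3$ at $s=0$ is nonnegative. In other words,
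\begin{equation}\label{f:variation}
{\rm Re}\int\FF{F}_0\,\overline{(\FF\psi_1-\FF\psi_0)}\ge0\,.
\end{equation}
Taking $\psi_1=\psi_0+1_{\{x\}}$ with $x\in D$, we see that $F_0\ge0$ on $D$. Taking $\psi_1=1_W$, we see that $\sum_{x\in W}F_0(x)\ge\kappa^3$ for every $W\subseteq X$ with $|W|\ge|X|/2$. Consequently, fewer than half of the elements $x\in X$ satisfy $F_0(x)<\kappa^3/|X|$. Let $X'$ consist of the other elements of $X$, and put $F=|X|\kappa^{-3}F_0$. This gives 1).

If $D$ is finite, then $\|\psi_0\|_{(\infty)}\le\sum_x\psi_0(x)\le|D|^{1/2}\|\psi_0\|_{(2)}\le|D|^{1/2}\|\psi_0\|_{(3)}$. The Fourier transforms of both functions in 3) have modulus proportional to $|\FF\psi_0|^2$, and 3) follows.
\end{proof}

For sets $X',X''\subseteq X\subseteq\F^*$ and $Y',Y''\subseteq Y\subseteq\F^*$, consider the system
\begin{equation}\label{f:system}
x+u=x'+u'\,,\qquad y+v=y'+v'\,,\qquad xy=x'y'\,,
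\end{equation}
where $x,x'\in X'$, $u,u'\in X''$, $y,y'\in Y'$ and $v,v'\in Y''$. As in \cite{Sh}, it expresses the equality of two products, namely $[x,v,0]\cdot[u,y,0]=[x',v',0]\cdot[u',y',0]$. If $x=x'$, then $(u,y,v)=(u',y',v')$, so there are at most $|X|^2|Y|^2$ such solutions. Let $\sigma$ be the number of solutions with $x\ne x'$. If each of the four subsets contains at least a quarter of $X$ or of $Y$, respectively, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{f:CS}
\big|[X,Y,0]^2\big|\gg\frac{|X|^4|Y|^4}{|X|^2|Y|^2+\sigma}\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Removing zero from $X$ and from $Y$ at most halves these sets. So it suffices to treat nonempty $X,Y\subset\F^*$, with $\log(2|X||Y|)$ in place of $\log(|X||Y|)$.

The additive group $\Gr$ generated by $X$ is isomorphic to $\Z^r$. Apply Lemma \ref{l:majorants} with $D=\Gr$, so that both $F$ and $\psi$ are nonnegative everywhere. To make their supports finite, take the Fej\'er cutoff $\omega(x)=\prod_{i=1}^r\max\{0,1-|x_i|/M\}$, where the integer $M$ is so large that $\omega\ge1/2$ on $X$. Since $\FF\omega\ge0$ and $\int\FF\omega=1$, multiplication by $\omega$ increases none of the norms $\|\cdot\|_{(q)}$. Put $f=2\omega F$ and $h=(2\omega\psi)\circ(2\omega\psi)$. These functions have finite support, and by \eqref{f:circ}
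\begin{equation}\label{f:X}
f\ge1_{X'}\,,\qquad h\ge r_{X''-X''}\,,\qquad \|f\|_{(3/2)}^2\|h\|_{(3/2)}\ll\frac{|X|^2}{\kappa(\Gr)^2}\cdot\kappa(\Gr)^2=|X|^2\,.
\end{equation}
In the same way we find $Y',Y''\subseteq Y$ and finitely supported functions $g,h'$ with
\begin{equation}\label{f:Y}
g\ge1_{Y'}\,,\qquad h'\ge r_{Y''-Y''}\,,\qquad \|g\|_{(3/2)}^2\|h'\|_{(3/2)}\ll|Y|^2\,.
\end{equation}

Given a solution of \eqref{f:system}, put $\rho=y'/x=y/x'$. Then $\rho$ belongs to $T:=Y/X$, and
\[
y'=\rho x\,,\qquad y=\rho x'\,,\qquad u'-u=x-x'\,,\qquad v-v'=\rho(x-x')\,.
\]
For the solutions counted by $\sigma$, the elements $x$, $x'$ and $x-x'$ are nonzero. All our majorants are nonnegative, and hence
\[
\sigma\le\sum_{\rho\in T}\ \sum_{x,x'}B_\rho(f,g)(x)\,B_\rho(f,g)(x')\,B_\rho(h,h')(x-x')\,.
\]
Apply \eqref{f:Holder} to the inner sum, then H\"older's inequality in $\rho$, and then Corollary \ref{c:third}. In view of \eqref{f:X} and \eqref{f:Y}, we obtain
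\[
\sigma\le\NN_T(f,g)^2\,\NN_T(h,h')\ll|X|^2|Y|^2\log^3(2|X||Y|)\,.
\]
Together with \eqref{f:CS}, this proves the theorem.
\end{proof}

Recall that $\HH_n$ consists of the triples $[x,y,z]\in\F^n\times\F^n\times\F$. The multiplication law is the same as in $\HH$, with $xy'$ understood as the scalar product.

\begin{corollary}\label{c:Hn}
Let $\F$ have characteristic zero, and let $\A=[X_1\times\dots\times X_n,\,Y_1\times\dots\times Y_n,\,Z]$ be a finite nonempty brick in $\HH_n$ with $|X_i|,|Y_i|\ge2$ for all $i$. Put $M=\max_i|X_i||Y_i|$. Then
\[
|\A^2|\gg\Big(|Z|+\frac{M}{\log^3M}\Big)\prod_{i=1}^n|X_i||Y_i|\,.
\]
\end{corollary}

\begin{proof}
The term with $|Z|$ is the trivial bound $|\A^2|\ge|\A|$. Suppose that $M=|X_1||Y_1|$. In a product of two elements of $\A$, fix both central coordinates, and fix the coordinates of the second factor with indices $2,\dots,n$. Each choice of the coordinates of the first factor with indices $2,\dots,n$ gives $|[X_1,Y_1,0]^2|$ products, and different choices give different products. It remains to apply Theorem \ref{t:main}.
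\end{proof}

If all sides are initial intervals of positive integers, then $|\A^2|\ll_n(|Z|+M)\prod_i|X_i||Y_i|$. So, for fixed $n$, Corollary \ref{c:Hn} is sharp up to the logarithm for all side lengths.

In $\F_p$ there is no suitable cutoff, and the choice $D=\F_p$ gives no useful bound for $L$ in Proposition \ref{p:third}. Instead, we require $F$ to be nonnegative only where this is needed.

\begin{proof}[Proof of Theorem \ref{t:main_p}]
We may assume that $0\notin A$ and $N:=|A|\ge2$. Put $T=(A/A)\setminus\{1\}$, and define
\[
D_0=A\,,\qquad D_{j+1}=D_j\cup\Big\{\frac{a-b}{1-t} ~:~ a,b\in D_j,\ t\in T\Big\}\,.
\]
Then $|D_{j+1}|\le N^2|D_j|^2$, whence $N^2|D_j|\le N^{3\cdot2^j}$. Put $L=N^{3\cdot2^k}$, so that $|D_k|\le L$ and $p\ge L^6$.

We use Lemma \ref{l:majorants} with $X=A$ and $\Gr=\F_p$. By \eqref{f:kappa} we have $\kappa(D_0)/\kappa(D_k)\le2N^{1/6}$. Hence there is $j<k$ with $\kappa(D_j)\le2N^{1/(6k)}\kappa(D_{j+1})$. Take $F$ and $A'$ from part 1) of the lemma for $D=D_{j+1}$. Take $\psi$ and $A''$ from part 2) for $D=D_j$, and put $h=\psi\circ\psi$. Then
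\begin{equation}\label{f:Fh}
\|F\|_{(3/2)}^2\|h\|_{(3/2)}\ll N^{2+1/(3k)}\,.
\end{equation}

Consider \eqref{f:system} with $X'=Y'=A'$ and $X''=Y''=A''$. Grouping the solutions according to $t=x'/x=y/y'$, we get
\[
\sigma=\sum_{t\in T}m_0(t)^2\,,\qquad m_0(t)=\sum_x1_{A'}(x)\,1_{A'}(tx)\,r_{A''-A''}((1-t)x)\,.
\]
For $t\in\F_p\setminus\{0,1\}$ define the real number
\[
m(t)=\sum_{x\ne0}F(x)F(tx)h((1-t)x)\,.
\]
Let $t\in T$ and $h((1-t)x)\ne0$. Then $(1-t)x=a-b$ for some $a,b\in D_j$. As $t^{-1}\in T$, both $x=(a-b)/(1-t)$ and $tx=(b-a)/(1-t^{-1})$ lie in $D_{j+1}$, where $F\ge1_{A'}$. Since $h\ge r_{A''-A''}$, it follows that $m(t)\ge m_0(t)$ for all $t\in T$. Therefore
\[
\sigma\le\sum_{t\ne0,1}m(t)^2=\sum_{\rho\in\F_p^*}\ \sum_{x,x'}B_\rho(F,F)(x)\,B_\rho(F,F)(x')\,B_\rho(h,h)(x-x')\,.
\]
Here we have expanded the square, denoted the two summation variables by $x$ and $\rho x$, and put $x'=tx$. By part 3) of Lemma \ref{l:majorants}, Proposition \ref{p:third} applies to $F$ and to $h$. Using it together with \eqref{f:Holder} and \eqref{f:Fh}, we find
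\[
\sigma\le\NN_{\F_p^*}(F,F)^2\,\NN_{\F_p^*}(h,h)\ll N^{4+2/(3k)}\log^3L\ll_kN^{4+1/k}\,.
\]
The theorem now follows from \eqref{f:CS}.
\end{proof}

\section{On sums and products in the prime field}

For the exponent $4$ the extremal majorant is nonnegative automatically, and this lets us treat sets of all sizes. For a nonempty subset $A$ of a finite abelian group $\Gr$ put
\[
\cp(A)=\max_\varphi\ \E(\varphi)^{-1}\,,
\]
where $\varphi$ runs over the probability measures on $A$. The energy $\E(\varphi)$ is the squared $\ell^2$--norm of a probability measure on $A+A$, and also of one on $A-A$. Hence
\begin{equation}\label{f:cap}
\cp(A)\le\min\{|A+A|,|A-A|\}\le|A|^2\,.
\end{equation}
The function in the next lemma is an analogue of the equilibrium potential from potential theory.

\begin{lemma}\label{l:equilibrium}
There is a function $F\ge1_A$ on $\Gr$ such that
\[
\sum_xF(x)=\cp(A)\,,\qquad \sum_xF(x)^2\le\cp(A)\,,\qquad \|F\|_{(4/3)}=\cp(A)^{1/4}\,.
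\]
\end{lemma}

\begin{proof}
Let $\varphi$ be an extremal measure, and put
\[
F(x)=\cp(A)\sum_{a+b-c=x}\varphi(a)\varphi(b)\varphi(c)\ge0\,.
\]
For $x\in A$, the derivative of $\E((1-s)\varphi+s1_{\{x\}})$ at $s=0$ equals $4\E(\varphi)(F(x)-1)$. It is nonnegative, so $F(x)\ge1$. The three displayed relations follow from $\FF F=\cp(A)|\FF\varphi|^2\FF\varphi$, since $|\FF\varphi|\le1$ and $\int|\FF\varphi|^4=\cp(A)^{-1}$.
\end{proof}

For $A\subseteq\F_p^*$ we write $\cp^+(A)$ and $\cp^\times(A)$ for the capacities of $A$ in the groups $\F_p$ and $\F_p^*$.

\begin{theorem}\label{t:cap}
Let $A\subseteq\F_p^*$ be nonempty. Then
\begin{equation}\label{f:cap1}
|A|\le\frac{\cp^+(A)\cp^\times(A)}{p-1}+O\Big(\cp^+(A)^{1/2}\cp^\times(A)^{1/4}\log^{3/4}(2|A|)\Big)
\end{equation}
and
\begin{equation}\label{f:cap2}
\E^\times(A)\le\frac{\cp^+(A)^4}{p-1}+O\Big(\cp^+(A)^2\log^3(2|A|)\Big)\,.
\end{equation}
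\end{theorem}

\begin{proof}
Let $F$ and $G$ be the majorants of $A$ given by Lemma \ref{l:equilibrium} in the groups $\F_p$ and $\F_p^*$, respectively. Put $\Phi(\chi)=\sum_xF(x)^2\chi(x)$, so that $\Phi(\chi_0)\le\cp^+(A)$. We have $\|F\|_{(\infty)}=\cp^+(A)$, and by \eqref{f:cap} Proposition \ref{p:fourth} applies with $L=2|A|^2$. It gives
\begin{equation}\label{f:Phi}
\frac1{p-1}\sum_{\chi\ne\chi_0}|\Phi(\chi)|^4\ll\cp^+(A)^2\log^3(2|A|)\,.
\end{equation}
Since $F^2\ge1_A$, we have $\E^\times(A)\le(p-1)^{-1}\sum_\chi|\Phi(\chi)|^4$, and \eqref{f:cap2} follows. Next, by the inversion formula on $\F_p^*$,
\[
|A|\le\sum_{x\ne0}F(x)^2G(x)=\frac1{p-1}\sum_\chi\Phi(\chi)\FF G(\chi)\,.
\]
The principal character contributes at most the first term of \eqref{f:cap1}. To the remaining sum we apply H\"older's inequality, using \eqref{f:Phi} and $\|G\|_{(4/3)}=\cp^\times(A)^{1/4}$.
\end{proof}

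\begin{proof}[Proof of Theorem \ref{t:sp}]
Apply \eqref{f:cap1} to $A\setminus\{0\}$. By \eqref{f:cap}, the two capacities are at most $|S|$ and $|\Pi|$. One of the two terms on the right--hand side of \eqref{f:cap1} is at least $|A|/4$, and this is the required alternative.
\end{proof}

The last proof follows the greedy scheme of \cite{BW} and \cite{RSS}.

\begin{proof}[Proof of Corollary \ref{c:BW}]
If $0\in A$, we put it into $B$, which increases $\E^+(B)^{1/4}$ by at most one. So let $A\subseteq\F_p^*$ and $|A|=N$, and put $K(n)=\min\{n^{4/3}/\log(2N),\,\sqrt{pn}\}$.

Let $A'\subseteq A$ have size $n\ge1$. By \eqref{f:cap1} there is a probability measure $\varphi$ on $A'$ with $\E(\varphi)\ll1/K(n)$, where $\E$ is one of $\E^+$ and $\E^\times$. Arrange its values as $\varphi_1\ge\dots\ge\varphi_n$. Their sum is one, so $s\varphi_s\gg1/\log(2N)$ for some $s$. The set $W$ of the $s$ heaviest points then satisfies
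\[
\E(W)^{1/4}\le\varphi_s^{-1}\E(\varphi)^{1/4}\ll|W|\,K(n)^{-1/4}\log(2N)\,.
\]
Start with $A'=A$ and remove such sets $W$ one after another until nothing is left. Let $B$ be the union of those for which $\E=\E^+$, and let $C$ be the union of the others. Since $\E^{1/4}$ is a norm and $K$ is increasing,
\[
\E^+(B)^{1/4}+\E^\times(C)^{1/4}\ll\log(2N)\sum_{n=1}^NK(n)^{-1/4}\ll N\,K(N)^{-1/4}\log(2N)\,.
\]
This is the required bound in $\F_p$.

In characteristic zero, use Theorem \ref{t:VWW} to map $A$ injectively into $\F_p$ with $p>|A|^2$. Such a homomorphism does not decrease either energy of any subset of $A$, so we can pull the partition back.
\end{proof}

\section{Concluding remarks}

Our argument does not distinguish sums from differences. In particular, \eqref{f:cap2} and Theorem \ref{t:VWW} show that
\[
\E^\times(A)\ll|A-A|^2\log^3|A|
\]
for any finite $A\subset\C^*$ with $|A|\ge2$. The geometric argument of \cite{Solymosi} gives a bound of this kind only for $A+A$.

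In Theorem \ref{t:main} we estimated the number of solutions of \eqref{f:system} only after passing to dense subsets of $X$ and $Y$. We have not shown that the full system, with all eight variables in $A$, has $O_\eps(|A|^{4+\eps})$ solutions. Nor do we settle the problem on mixed energies posed at the end of \cite{Sh}. Finally, the range of $|A|$ in Theorem \ref{t:main_p} shrinks as the exponent approaches $4$, whereas Theorem \ref{t:sp} has no restriction of this kind.

\bigskip

{\bf Problem.} Is it true that $|[A,A,0]^2|\gg_\eps|A|^{-\eps}\min\{|A|^4,\,p|A|^2\}$ for every nonempty $A\subseteq\F_p$? Intervals show that this would be best possible.

\begin{thebibliography}{99}

\bibitem{AHKPV} D.N.V. Anh, L.Q. Ham, D. Koh, T. Pham, L.A. Vinh, {\it On a theorem of Hegyv\'ari and Hennecart}, arXiv:1907.09075.

\bibitem{Bachelis} G.F. Bachelis, {\it On the upper and lower majorant properties in $L^p(G)$}, Quart. J. Math. 24 (1973), 119--128.

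\bibitem{BW} A. Balog, T.D. Wooley, {\it A low--energy decomposition theorem}, Quart. J. Math. 68 (2017), 207--226.

\bibitem{BSSZ} T.F. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, {\it The sum--product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BKT} J. Bourgain, N. Katz, T. Tao, {\it A sum--product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{Cushman} A. Cushman, {\it A note on the sum--product problem and the convex sumset problem}, arXiv:2512.13849.

\bibitem{ES} P. Erd\H{o}s, E. Szemer\'edi, {\it On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 213--218.

\bibitem{Ford} K. Ford, {\it The distribution of integers with a divisor in a given interval}, Ann. of Math. 168 (2008), 367--433.

\bibitem{Fournier} J.J.F. Fournier, {\it Majorants and $L^p$ norms}, Israel J. Math. 18 (1974), 157--166.

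\bibitem{Garaev} M.Z. Garaev, {\it The sum--product estimate for large subsets of prime fields}, Proc. Amer. Math. Soc. 136 (2008), 2735--2739.

\bibitem{GR} B. Green, I.Z. Ruzsa, {\it On the Hardy--Littlewood majorant problem}, Math. Proc. Cambridge Philos. Soc. 137 (2004), 511--517.

\bibitem{HH} N. Hegyv\'ari, F. Hennecart, {\it Expansion for cubes in the Heisenberg group}, Forum Math. 30 (2018), 227--236.

\bibitem{KS} S.V. Konyagin, I.D. Shkredov, {\it On sum sets of sets having small product set}, Proc. Steklov Inst. Math. 290 (2015), 288--299.

\bibitem{Lewko} M. Lewko, {\it A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{MX} C. Miao, R. Xie, {\it The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{MS} A. Mohammadi, S. Stevens, {\it Attaining the exponent $5/4$ for the sum--product problem in finite fields}, Int. Math. Res. Not. 2023, no.~4, 3516--3532.

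\bibitem{MPRRS} B. Murphy, G. Petridis, O. Roche--Newton, M. Rudnev, I.D. Shkredov, {\it New results on sum--product type growth over fields}, Mathematika 65 (2019), 588--642.

\bibitem{MW} B. Murphy, J. Wheeler, {\it Growth in some finite three--dimensional matrix groups}, arXiv:2005.05077.

\bibitem{RSS} M. Rudnev, I.D. Shkredov, S. Stevens, {\it On the energy variant of the sum--product conjecture}, Rev. Mat. Iberoam. 36 (2020), 207--232.

\bibitem{Sh} I.D. Shkredov, {\it Some remarks on products of sets in the Heisenberg group and in the affine group}, arXiv:1907.03357.

\bibitem{Solymosi} J. Solymosi, {\it Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.

\bibitem{VWW} V.H. Vu, M.M. Wood, P.M. Wood, {\it Mapping incidences}, J. London Math. Soc. 84 (2011), 433--445.

\bibitem{Xue} B. Xue, {\it Asymmetric estimates and the sum--product problems}, Acta Arith. 198 (2021), 289--311.

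\end{thebibliography}

\end{document}
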